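\documentclass[3p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\cC{\mathcal{C}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}\def\cN{\mathcal{N}}
\def\ALG{\mathsf{ALG}}\def\KL{\mathrm{KL}}\def\Ent{\mathrm{Ent}}\def\Id{\mathrm{Id}}
\def\ex{\mathrm{ex}}\def\law{\mathrm{law}}\def\err{\mathrm{err}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}
\begin{frontmatter}

\title{The Algorithmic Threshold of Spin Glasses for Oblivious Computation
in Linear Time and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximization of an Ising mixed $p$-spin Hamiltonian on $N$ spins
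by algorithms that run in linear time, use $O(N)$ bits of memory, and read the
couplings in an arbitrary order which does not depend on their values. We prove
that such an algorithm exceeds the threshold $\ALG$ of El Alaoui, Montanari and
Sellke only with exponentially small probability, and that $\ALG$ can be
approached within this class, for every finite mixture. Earlier hardness results
at $\ALG$ assume that the output is a stable function of the couplings. Ours
restricts only the resources and the access pattern. The main tool is an entropic
regularity lemma for protocols whose speakers observe overlapping sets of
couplings. It allows us to compare such a protocol with the stochastic control
problem that defines $\ALG$.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Mean field spin glasses go back to Sherrington and Kirkpatrick \cite{SK}, and
have become a standard test case for the average-case complexity of non-convex
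optimization. Their maximum is given by the Parisi formula, see Talagrand
\cite{Tal06}, Panchenko \cite{Pan}, and Auffinger and Chen \cite{AC17}.

We work with the following model. Fix a finite nonempty set $\mathcal P$ of
integers $p\ge2$, constants $c_p>0$ and $h\in\R$, and put
$\xi(t)=\sum_{p\in\mathcal P}c_p^2t^p$. Let $E$ be the disjoint union of the sets
$[N]^p$, $p\in\mathcal P$. The couplings $G=(G_e)_{e\in E}$ have the standard
Gaussian law $\gamma$. One wants to maximize over $x\in\{-1,1\}^N$
\begin{equation}\label{ham}
H_N(x)=h\sum_{i=1}^Nx_i+\la G,\varphi(x)\ra,\qquad
\varphi(x):=\bigoplus_{p\in\mathcal P}c_pN^{-(p-1)/2}x^{\otimes p}.
\end{equation}
Let $T=\xi'(1)$, and let $q:[0,T]\to[0,1]$ be the inverse of $\xi'$. For a step
function $\zeta\ge0$ on $[0,T]$, let $\Phi_\zeta$ solve
\begin{equation}\label{pde}
\partial_\tau\Phi+\tfrac12\big(\partial_{yy}\Phi+\zeta(\tau)(\partial_y\Phi)^2\big)=0
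\end{equation}
with $\Phi_\zeta(T,y)=|y|$, and set
\[
\ALG:=\inf_\zeta\mathsf P(\zeta),\qquad
\mathsf P(\zeta):=\Phi_\zeta(0,h)-\frac12\int_0^T\zeta(\tau)q(\tau)\,d\tau .
\]
By It\^o's formula (see \cite{AC15,EMS}), with $\mathsf B$ a Brownian motion and
$\mu$ ranging over adapted $[-1,1]$-valued controls,
\begin{equation}\label{control}
\Phi_\zeta(0,h)=\sup_\mu\E\Big[\Big|h+\mathsf B_T+\int_0^T\zeta\mu\,d\tau\Big|
-\frac12\int_0^T\zeta\mu^2\,d\tau\Big].
\end{equation}
Thus $\mathsf P$ is Lipschitz in $L^1$, and after the change of time
$\tau=\xi'(t)$ the number $\ALG$ is the extended Parisi value of \cite{EMS}. The
limit of $\max H_N/N$ is the infimum of $\mathsf P$ over nondecreasing $\zeta$.
It is strictly larger than $\ALG$ in many cases, for instance for pure models of
even degree $p\ge4$ with $h=0$, see \cite{HS}.

Following Subag \cite{Sub} and Montanari \cite{Mon19}, El Alaoui, Montanari and
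Sellke \cite{EMS} and Sellke \cite{Sel} gave message passing algorithms which
reach $\ALG$ when the extended variational problem has a minimizer. It is
conjectured that no efficient algorithm does better \cite{HS}. The evidence comes
from the overlap gap property. Gamarnik and Jagannath \cite{GJ} and Gamarnik,
Jagannath and Wein \cite{GJW} showed that message passing, low-degree polynomials
and shallow circuits miss the maximum. Huang and Sellke \cite{HS} proved that, for
even mixtures, no Lipschitz (or overlap concentrated) algorithm exceeds $\ALG$;
see also \cite{HS25} for low-degree polynomials.

These arguments all use that the output changes little when the couplings are
slightly perturbed. Cheap computations need not have this property: they can
branch on a parity, or hash their input. Moreover, an overlap gap does not by
itself imply hardness \cite{LS}. One may therefore ask whether $\ALG$ is the
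threshold in a machine model that limits resources and assumes no stability. The
classical model for unconditional time--space bounds is the branching program,
see Alon and Maass \cite{AM} and Babai, Nisan and Szegedy \cite{BNS} for oblivious
programs, and Beame, Saks, Sun and Vee \cite{BSSV} for general ones.

We answer this question for oblivious programs of linear length with $O(N)$ bits
of memory. As in \cite{AM,BNS}, we cut the computation into segments, each of
which reads a small fraction of the couplings. The usual next step discards most
of the input so that the segments read disjoint sets. This is not available here,
since every coupling contributes to the energy. When the sets overlap, the
conditional law of $G$ given the memory states is not a product. Segments can use
shared couplings as secret keys, and a later segment can then disclose information
about couplings that it does not read.

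We show that this effect can be removed by letting each segment publish $O(N)$
additional nats about its own couplings. This regularity lemma is the main new
ingredient. It is related to hypergraph regularity \cite{RS,Gow}, to Tao's
information-theoretic regularity lemma \cite{Tao}, to the sparse graph
decompositions of \cite{AFKLM}, and to the decompositions of measures with small
entropy deficit due to Eldan \cite{Eld} and Austin \cite{Aus}. After
regularization, the algorithm behaves as a discrete-time controlled system which
is locally consistent with \eqref{control}, in the spirit of Kushner and Dupuis
\cite{KD}. We conclude by a verification argument, a form of the duality between
martingale control and the Parisi equation used in \cite{EMS}.

Section~\ref{s:main} introduces the models of computation and states the results.
Section~\ref{s:scheme} gives a program that approaches $\ALG$. The regularity
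lemma is proved in Section~\ref{s:reg}, and the hardness theorem in
Section~\ref{s:proof}.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ and $\|\cdot\|_{op}$ for
the Frobenius and operator norms, and $\Pi_V$ for the orthogonal projection onto
$V$. Relative entropy, entropy and mutual information are denoted by $\KL$, $\Ent$
and $I$. The letter $C$ stands for constants independent of $N$.

\section{Oblivious algorithms for the optimization problem}\label{s:main}

\subsection{Programs and protocols}

\begin{definition}
An \emph{oblivious program} consists of a fixed sequence of addresses
$e_1,\dots,e_n\in E$, a fixed initial state $s_0$, and Borel maps $F_t$. It
computes the states $s_t=F_t(s_{t-1},G_{e_t})$, and its output $x\in\{-1,1\}^N$ is
a function of $s_n$. It is an \emph{$(L,K)$-program} if the states have at most
$KN$ bits and, for each $p\in\mathcal P$, at most $LN^p$ terms of the address
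sequence lie in $[N]^p$. A randomized program is a mixture of such programs,
independent of $G$.
\end{definition}

The maps $F_t$ are arbitrary, and the addresses may depend on the random seed. For
a pure model, the condition on the addresses says that the running time is linear
in the size of the input.

\begin{example}
When run in finite precision, the following are $(L,K)$-programs: Glauber dynamics
and simulated annealing with $O(N)$ updates in a random or prescribed order;
first-order methods with $O(1)$ iterations and $O(1)$ bits per coordinate; and any
algorithm with $O(N)$ bits of memory that makes $O(1)$ passes over the couplings,
in a different order in each pass.
\end{example}

The hardness result holds in a stronger model, which allows exhaustive search on
small sets of couplings.

\begin{definition}
An \emph{$(r,\delta,K)$-protocol} consists of sets $B_1,\dots,B_r\subseteq E$ with
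$|B_k\cap[N]^p|\le\delta N^p$ for all $k$ and $p$, and of messages
$M_1,\dots,M_r$ of at most $KN$ bits each. The message $M_k$ is a Borel function
of $M_1,\dots,M_{k-1}$ and $(G_e)_{e\in B_k}$. The output $x\in\{-1,1\}^N$ is a
function of the messages. The sets $B_k$ may overlap arbitrarily.
\end{definition}

\subsection{Main theorems}

\begin{theorem}\label{main}
Let $\varepsilon>0$.

$\mathrm{(i)}$ For all $L,K$ there is $c>0$ such that, for $N$ large enough, the
output of every randomized $(L,K)$-program satisfies
\[
\P\big(H_N(x)\ge(\ALG+\varepsilon)N\big)\le e^{-cN}.
\]

$\mathrm{(ii)}$ There are $L,K$ and randomized $(L,K)$-programs for which
$\P\big(H_N(x)\ge(\ALG-\varepsilon)N\big)\to1$.
\end{theorem}

\begin{theorem}\label{protocol}
For all $\varepsilon,L>0$ there is $\delta_0>0$ with the following property. If
$\delta\le\delta_0$, $r\le L/\delta$ and $K>0$, then there is $c>0$ such that, for
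$N$ large enough, the output of every $(r,\delta,K)$-protocol satisfies
$\P(H_N(x)\ge(\ALG+\varepsilon)N)\le e^{-cN}$.
\end{theorem}

\begin{remark}
We know of no earlier hardness result at $\ALG$ for branching programs.
Theorem~\ref{main} includes odd mixtures, and it does not assume that a minimizer
of $\mathsf P$ exists. Our proof gives no explicit value of $c$. It does not cover
addresses that depend on the couplings, or $N\log N$ bits of memory, and the
conjecture for all polynomial-time algorithms remains open.
\end{remark}

\section{An implementable scheme attaining the threshold}\label{s:scheme}

This section proves Theorem~\ref{main}(ii). The scheme is the incremental message
passing of \cite{Mon19,EMS,Sel}, with a separation argument in place of the
minimizer.

\subsection{A martingale with large second moments}

We consider $[-1,1]$-valued martingales $M$ in the filtration generated by
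$\mathsf B$ and an independent uniform variable.

\begin{lemma}\label{mart}
For $\alpha\in(0,1)$ there is such a martingale with
$\E[(h+\mathsf B_T)M_T]\ge\ALG-C\alpha$, and with
$\E M_\tau^2\ge q(\tau)+\alpha^2/2$ whenever $q(\tau)\le1-\alpha$.
\end{lemma}

\begin{proof}
Given a control $\mu$ in \eqref{control}, let $M_T$ be the sign of the quantity
inside the absolute value. Since $\mu M-\mu^2/2\le M^2/2$, we obtain
\begin{equation}\label{dual}
\mathsf P(\zeta)\le\sup_M\Big\{\E[(h+\mathsf B_T)M_T]
+\frac12\int_0^T\zeta(\tau)\big(\E M_\tau^2-q(\tau)\big)d\tau\Big\}.
\end{equation}
Divide $[0,T]$ into intervals $I_j$ on which $q$ varies by at most $\alpha^2/4$.
Put $u_0=\E[(h+\mathsf B_T)M_T]$ and $u_j=\int_{I_j}(\E M_\tau^2-q(\tau))d\tau$.
The set of attainable vectors $(u_0,u_1,\dots)$ is convex, by mixing at time $0$.
Suppose that none has $u_0\ge\ALG-\alpha$ and $u_j\ge0$ for all $j\ge1$. By
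separation, there are $\lambda_j\ge0$, not all zero, with
$\sum_{j\ge0}\lambda_ju_j\le\lambda_0(\ALG-\alpha)$ on this set. The choice
$M\equiv1$ shows that $\lambda_0>0$. Taking $\zeta=2\lambda_j/\lambda_0$ on $I_j$
in \eqref{dual} gives $\mathsf P(\zeta)\le\ALG-\alpha$, which is impossible.

Hence some $M$ has $u_0\ge\ALG-\alpha$ and all other $u_j\ge0$. As $\E M_\tau^2$
is nondecreasing, $\E M_\tau^2\ge q(\tau)-\alpha^2/2$ for all $\tau$. It remains
to replace $M$ by the constant $1$ with probability $\alpha$.
\end{proof}

\subsection{The scheme and its implementation}

We use the state evolution theorem of \cite{EMS} (see also \cite[Section 2]{Sel}).
Write $\widetilde H=\la G,\varphi(\cdot)\ra$. Let
$f_\ell:\R^{\ell+1}\to[-1,1]$ be Lipschitz. Let $Z^0$ be uniform on $[0,1]$, and
let $(Z^j)_{j\ge1}$ be an independent centered Gaussian sequence with
\[
\E Z^{j+1}Z^{\ell+1}=\xi'(\E F_jF_\ell),\qquad F_\ell:=f_\ell(Z^0,\dots,Z^\ell).
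\]
Start from a vector $z^0$ with i.i.d.\ uniform coordinates, and iterate
\[
m^\ell=f_\ell(z^0,\dots,z^\ell),\qquad
z^{\ell+1}=\nabla\widetilde H(m^\ell)
-\sum_{j=1}^\ell\xi''(\E F_\ell F_{j-1})\,\E[\partial_jf_\ell]\,m^{j-1},
\]
where $f_\ell$ acts coordinatewise. The theorem states that the empirical law of
the coordinates of $(z^0,\dots,z^\ell)$ converges in probability, in the
$2$-Wasserstein distance, to the law of $(Z^0,\dots,Z^\ell)$.

Fix $n$ and put $\rho_j=\E F_nF_{j-1}$. Apply the theorem with $sf_n$ in place of
$f_n$, for $s\in[0,1]$. Gaussian integration by parts gives
\[
N^{-1}\la\nabla\widetilde H(sm^n),m^n\ra\longrightarrow
\sum_{j=1}^n\big(\xi'(s\rho_j)+s\rho_j\xi''(s\rho_j)\big)\E[\partial_jf_n].
\]
Both sides are polynomials in $s$ of bounded degree. Integrating over $s$, we get
\begin{equation}\label{energy}
H_N(m^n)/N\longrightarrow h\,\E F_n+\sum_{j=1}^n\xi'(\rho_j)\,\E[\partial_jf_n].
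\end{equation}
If $Z=(Z^1,\dots,Z^n)$ is nondegenerate, then
$(\E[\partial_jf_n])_j=\mathrm{Cov}(Z)^{-1}\E[ZF_n]$. In this form the right side
of \eqref{energy} makes sense for Borel $f_j$. It is continuous under bounded
$L^2$ approximation of the $f_j$, because nondegenerate Gaussian laws depend
continuously on their covariance in total variation.

Take $M$ from Lemma~\ref{mart}, and set $\tau_0=0$,
$\tau_{j+1}=\xi'(\E M_{\tau_j}^2)$. Then $q(\tau_j)$ grows by at least
$\alpha^2/2$ at each step, up to the first $n$ with $q(\tau_n)>1-\alpha$. Let
$Z^j=\mathsf B_{\tau_j}$, and encode the uniform variable and the Brownian bridges
between the $\tau_j$ in $Z^0$. Then $M_{\tau_j}=f_j(Z^0,\dots,Z^j)$ for Borel
functions $f_j$, and the covariance recursion above holds. Moreover
$\xi'(\rho_j)=\tau_j=\E Z^jZ^n$, so the right side of \eqref{energy} equals
\[
\E[(h+\mathsf B_{\tau_n})M_{\tau_n}]\ge\ALG-C\alpha-\sqrt{T-\tau_n}\ge\ALG-C\sqrt\alpha .
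\]
For small $\alpha$, we can thus choose Lipschitz $f_j$ for which the limit in
\eqref{energy} exceeds $\ALG-\varepsilon/2$.

To implement the scheme, round every $z^\ell$ to a grid of fixed mesh, and abort
if its norm exceeds $C\sqrt N$. Such a vector can be stored in $O(N)$ bits. A
gradient is computed one coordinate at a time, with an accumulator of $O(\log N)$
bits, and each coupling in $[N]^p$ is read at most $p$ times per gradient. With
high probability, $\nabla\widetilde H$ is $C$-Lipschitz and has norm at most
$C\sqrt N$ on $[-1,1]^N$ (see \cite[Proposition 2.1]{Sel}). A small enough mesh
therefore costs at most $\varepsilon N/4$ in energy.

Finally, draw independent signs $x_i$ with means $m^n_i$. By a union bound, the
monomials of $\widetilde H$ with a repeated index contribute $O(\sqrt N)$
uniformly on the cube. The rest of $H_N$ is multilinear, so the rounding preserves
its mean, and its variance is $O(N)$ by the Efron--Stein inequality. This proves
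Theorem~\ref{main}(ii).

\section{Protocols with overlapping observations: regularization}\label{s:reg}

From now on all objects are sequences indexed by $N$. We fix a nonprincipal
ultrafilter on the integers. The symbols $\lim$, $o(\cdot)$ and $O(\cdot)$ refer
to it, and inequalities between expectations of order $N$ are understood up to
$o(N)$. Probability spaces are enlarged when needed.

We fix $(r,\delta,K)$-protocols. In order to obtain exponential bounds, we let $G$
have the law $\gamma$ \emph{conditioned on an event of probability $e^{-o(N)}$}.
Thus $\KL(\law(G)\|\gamma)=o(N)$.

\subsection{Records and their interactions}

The sets $B_1,\dots,B_r$ cut $E$ into $2^r$ cells, some of them possibly empty.
Let $\cC$ index the cells, and identify each $B_k$ with a subset of $\cC$. For
$A\subseteq\cC$, let $G_A$ be the couplings in the cells of $A$, and let
$\gamma_A$ be the standard Gaussian law on them.

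A \emph{record} $W$ is a sequence of random variables with values in standard
Borel spaces. Its deficit on $A$ is
\[
D_A(W):=\lim N^{-1}\,\E\,\KL\big(\law(G_A|W)\,\|\,\gamma_A\big).
\]
We say that $W$ is \emph{$A$-finite} if $D_A(W)<\infty$. The chain rule gives
\begin{equation}\label{chain}
D_A(W,S)=D_A(W)+\lim N^{-1}I(G_A;S|W),\qquad
D_{A\cup a}(W)=D_a(W)+D_A(W,G_a)\quad(a\notin A).
\end{equation}
We call $(W,S)$ an \emph{extension} of $W$. It is an extension \emph{from $B$} if,
given $(W,G_B)$, the variable $S$ is independent of $G$. Such an extension leaves
$D_A-D_B$ unchanged for every $A\supseteq B$.

\begin{definition}
For nonempty $A$ and $A$-finite $W$, we define recursively
\begin{gather*}
R_A(W):=D_A(W)-\sum_{\emptyset\ne A'\subsetneq A}\iota_{A'}(W),\qquad
\iota_A(W):=\inf\{R_A(W'):W'\text{ an $A$-finite extension of }W\},\\
\ex_A(W):=R_A(W)-\iota_A(W)=D_A(W)-\sum_{\emptyset\ne A'\subseteq A}\iota_{A'}(W)\ \ge0 .
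\end{gather*}
\end{definition}

One should think of $\iota_A$ as the dependence among all the cells of $A$ that
cannot be removed by revealing $O(N)$ nats, and of the excess $\ex_A$ as the
dependence that can. The recursion makes sense as long as $\iota_{A'}>-\infty$ for
the smaller sets, which Proposition~\ref{positive} will establish by induction.

Three facts follow from the definition. First, $\iota_A$ is nondecreasing under
extension. Second, for a single cell, $\iota_c=D_c$ and $\ex_c=0$. Third,
$\iota_A(W)$ depends only on the law of $(G_A,W)$, and the infimum may be
restricted to extensions from $A$. Indeed, $S$ can be replaced by a sample from
$\law(S|W,G_A)$.

\begin{lemma}\label{repair}
Suppose that $\iota_{A'}>-\infty$ for all nonempty $A'\subseteq A$. Let $W$ be
$A$-finite and $\emptyset\ne B\subseteq A$.

$\mathrm{(i)}$ For every $\eta>0$, there is an $A$-finite extension $W'$ of $W$
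from $B$ with $\ex_B(W')\le\eta$.

$\mathrm{(ii)}$ Every $A$-finite extension $W'$ of $W$ from $B$ satisfies
\[
\ex_A(W')+\sum_{A'\subseteq A,\ A'\not\subseteq B}\big(\iota_{A'}(W')-\iota_{A'}(W)\big)
\le\ex_A(W)+\ex_B(W').
\]
\end{lemma}

\begin{proof}
For (i), choose $W'$ with $R_B(W')\le\iota_B(W)+\eta\le\iota_B(W')+\eta$. For
(ii), the quantity
\[
D_A-D_B=\ex_A-\ex_B+\sum_{A'\subseteq A,\ A'\not\subseteq B}\iota_{A'}
\]
has the same value at $W$ and $W'$, and $\ex_B(W)\ge0$.
\end{proof}

Every term on the left side of (ii) is nonnegative. So if the excess is small, and
a speaker on $B$ ends his message with the extension in (i), then the excess stays
small and almost nothing is learned about any cell outside $B$.

\subsection{The regularity lemma}

\begin{proposition}\label{positive}
We have $\iota_A(W)\ge0$ for every nonempty $A$ and every $A$-finite $W$.
\end{proposition}

\begin{proof}
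For $a\notin A\ne\emptyset$ and an $(A\cup a)$-finite $W$, the record $(W,G_a)$ is
$A$-finite by \eqref{chain}. Put
\[
\psi_A(W):=\iota_A(W,G_a)-\iota_A(W)-\iota_{A\cup a}(W).
\]
We prove by induction on $n$ that $\iota_A\ge0$ when $|A|\le n$, and that
$\psi_A\ge0$ when $|A|\le n-1$. The case $n=1$ is clear. Assume the statement for
$n$, and let $|A|=n$ and $a\notin A$. Sums below run over nonempty sets.

\emph{Step 1: $\iota_{A\cup a}\ge0$.} By \eqref{chain} and $\iota_a=D_a$,
\[
R_{A\cup a}(W)=\ex_A(W,G_a)+\sum_{A'\subsetneq A}\psi_{A'}(W)
+\big(\iota_A(W,G_a)-\iota_A(W)\big)\ge0 .
\]
Hence $\iota_{A\cup a}\ge0$. The same computation gives, for every nonempty
$B\subseteq A$,
\begin{equation}\label{fiber}
\ex_{B\cup a}(W)=\ex_B(W,G_a)+\sum_{A'\subseteq B}\psi_{A'}(W).
\end{equation}
It remains to prove $\psi_A(W)\ge0$. We will extend $W$ so that all the other
terms on the right side of \eqref{fiber}, for $B=A$, become small, while $\psi_A$
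hardly increases. Fix $\eta>0$.

\emph{Step 2: making $\ex_A(\cdot,G_a)$ small.} Choose $S$ such that $(W,G_a,S)$
is $A$-finite and $R_A(W,G_a,S)\le\iota_A(W,G_a)+\eta$. The variable $S$ may carry
too much information about $G_a$, so we compress it. Let
$\mathsf i=I(G_A;S|W,G_a)=O(N)$. By the conditional form of the strong functional
representation lemma of Li and El Gamal \cite[Theorem 1]{LE}, we may realize $S$
as a function of $(G_A,W,G_a,Z)$, where $Z$ is independent of $(G_A,W,G_a)$ and
\[
\Ent(S|W,G_a,Z)\le\mathsf i+\log(\mathsf i+1)+C.
\]
Let $\nu$ be the rank of $S$ when its possible values are listed by decreasing
conditional probability given $(W,G_a,Z)$. The value of rank $\nu$ has probability
at most $1/\nu$, so $\E\log\nu\le\Ent(S|W,G_a,Z)$. Since
$\Ent(\nu)\le\E\log\nu+\log(1+\E\log\nu)+C$ for any positive integer variable, we
get $\Ent(\nu)\le\mathsf i+o(N)$.

Therefore $W_0:=(W,Z,\nu)$ is $(A\cup a)$-finite, and
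$D_A(W_0,G_a)\le D_A(W,G_a,S)$. Also $(W_0,G_a)$ determines $S$, so it is an
extension of $(W,G_a,S)$. By monotonicity of the $\iota_{A'}$, it follows that
$R_A(W_0,G_a)\le\iota_A(W,G_a)+\eta$. Hence
\[
\ex_A(W_0,G_a)\le\eta,\qquad\psi_A(W_0)\le\psi_A(W)+\eta .
\]

\emph{Step 3: making the $\psi_{A'}$, $A'\subsetneq A$, small.} Go through the
nonempty proper subsets $B$ of $A$ one at a time. At the $t$-th step, use
Lemma~\ref{repair}(i) to extend $W_{t-1}$ from $B\cup a$ to a record $W_t$ with
$\ex_{B\cup a}(W_t)\le\eta$. By \eqref{fiber} and the induction hypothesis,
\[
\ex_B(W_t,G_a)\le\eta,\qquad\psi_{A'}(W_t)\le\eta\quad\text{for }A'\subseteq B.
\]
Now $(W_t,G_a)$ is an extension of $(W_{t-1},G_a)$ from $B$.
Lemma~\ref{repair}(ii) shows that $\ex_A(W_t,G_a)\le(t+1)\eta$, and that
$\iota_{A'}(\cdot,G_a)$ increases by at most $(t+1)\eta$ for $A'\not\subseteq B$.
The other two terms of $\psi_{A'}$ can only decrease it. So for these sets,
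$\psi_{A'}$ increases by at most $(t+1)\eta$.

The final record $W_*$ thus satisfies $\ex_A(W_*,G_a)\le C_n\eta$,
$\psi_{A'}(W_*)\le C_n\eta$ for $A'\subsetneq A$, and
$\psi_A(W_*)\le\psi_A(W)+C_n\eta$. By \eqref{fiber},
\[
0\le\ex_{A\cup a}(W_*)\le\psi_A(W)+2^{n+1}C_n\eta .
\]
Letting $\eta\to0$ closes the induction.
\end{proof}

Since $\ex_\cC(W')\ge0$ and the $\iota_A$ are monotone, every $\cC$-finite
extension $W'$ of $W$ satisfies
\begin{equation}\label{BL}
\sum_{c\in\cC}\big(D_c(W')-D_c(W)\big)\le D_\cC(W')-D_\cC(W)+\ex_\cC(W).
\end{equation}
Thus, when the excess is small, the cells behave as if they were independent.

\subsection{Approximating posterior laws by Gaussian laws}

A \emph{model} for the cell $c$ and the record $W$ is a $W$-measurable
nondegenerate Gaussian law $\pi_c$ for $G_c$, whose covariance $\Sigma$ satisfies
$\Sigma\preceq\Id$ and $\mathrm{rank}(\Id-\Sigma)=O(N)$. Here and below, bounds on
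ranks and dimensions are deterministic. Put
\[
d_c(W,\pi_c):=\lim N^{-1}\E\,\KL\big(\law(G_c|W)\|\pi_c\big),\qquad
\mathrm{sl}_c(W,\pi_c):=d_c(W,\pi_c)-\inf d_c(W',\pi_c'),
\]
where the infimum is over all $c$-finite extensions $W'$ and all models $\pi_c'$
for $W'$. As in Lemma~\ref{repair}(i), an extension from $c$ and a new model make
the slack $\mathrm{sl}_c$ as small as we wish. If $W$ is extended and the model is
kept, the slack increases by at most the increase of $D_c$.

\begin{lemma}\label{gauss}
Let $W$ be $\cC$-finite, with models $\bigotimes_c\pi_c=\cN(\bar g,\Sigma)$, and
suppose that $\ex_\cC(W)+\sum_c\mathrm{sl}_c(W,\pi_c)\le\eta$. Let $U$ be discrete
with $\Ent(U)=O(N)$, and let $V\subseteq\R^E$ be a $(W,U)$-measurable subspace of
dimension $O(N)$. Then there is a vector $\widetilde G$, with conditional law
$\cN(0,\Sigma)$ given $(W,U)$, such that
\[
\E|\Pi_V(G-\bar g-\widetilde G)|^2\le2\,\Ent(U)+2\eta N.
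\]
\end{lemma}

\begin{proof}
After enlarging $V$, we may assume that it is a direct sum of subspaces of the
cells. Write $W'=(W,U)$. Fix $\sigma>0$, and let
$O=(O_c)_c=\Pi_V(G+\sigma\Xi)$, where $\Xi$ is an independent standard Gaussian
vector. The entropy inequality gives $\E|\Pi_VG|^2=O(N)$, so $(W',O)$ is
$\cC$-finite. Let $\pi_c^O$ be the law of $O_c$ when $G_c$ has the law $\pi_c$.

The Bayes update $\pi_c'$ of $\pi_c$ given $O_c$ is again a model. By the chain
rule,
\[
\lim N^{-1}\E\,\KL\big(\law(O_c|W')\|\pi_c^O\big)
=d_c(W',\pi_c)-d_c((W',O_c),\pi_c')
\le\mathrm{sl}_c(W,\pi_c)+\lim N^{-1}I(G_c;U|W).
\]
The expected relative entropy of $\law(O|W')$ with respect to the product of its
marginals is
\[
\Theta:=\sum_cI(G_c;O_c|W')-I(G;O|W').
\]
Applying \eqref{BL} to the extension $(W',O)$ gives
\[
\sum_cI(G_c;U|W)+\Theta\le I(G;U|W)+N\ex_\cC(W).
\]
Adding these bounds, we obtain
$\E\,\KL(\law(O|W')\|\bigotimes_c\pi_c^O)\le\Ent(U)+\eta N$.

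By Talagrand's inequality \cite{Tal96}, the squared $2$-Wasserstein distance to a
Gaussian law with covariance at most $(1+\sigma^2)\Id$ is at most $2(1+\sigma^2)$
times the relative entropy. Removing the noise from both laws changes the distance
by at most $2\sigma\sqrt{\dim V}$. We let $\sigma\to0$ after taking the limit in
$N$, and choose an optimal coupling measurably.
\end{proof}

\subsection{The regularized filtration}

Let $P_k$ be the projection onto the coordinates in $B_k$, and $Q_k=\Id-P_k$.

\begin{proposition}\label{filtration}
For every $\eta>0$, there are $\sigma$-fields $\cF_0\subseteq\dots\subseteq\cF_r$
such that $M_k$ is $\cF_k$-measurable, and $\cF_k$-measurable matrices
$0\preceq\Sigma_k\preceq\Id$ which commute with $P_1,\dots,P_r$, with
$\Sigma_0=\Id$ and $\mathrm{rank}(\Id-\Sigma_k)=O(N)$. Writing $g_k=\E[G|\cF_k]$,
they satisfy:
\begin{enumerate}
\item[$\mathrm{(R1)}$] $\E|g_k|^2=O(N)$, $\E|g_0|^2=o(N)$, and
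$\E\|\mathrm{Cov}(x|\cF_k)\|_F^2=o(N^2)$.
\item[$\mathrm{(R2)}$] $Q_k\Sigma_k=Q_k\Sigma_{k-1}$ and
$\E|Q_k(g_k-g_{k-1})|^2\le\eta N$.
\item[$\mathrm{(R3)}$] If $U$ is discrete with $\Ent(U)=O(N)$, and $V$ is an
$(\cF_k,U)$-measurable subspace of dimension $O(N)$, then there is $\widetilde G$
with conditional law $\cN(0,\Sigma_k)$ given $(\cF_k,U)$, such that
$\E|\Pi_V(G-g_k-\widetilde G)|^2\le4\,\Ent(U)+\eta N$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first recall the pinning argument of \cite{Mon08,RT}. Given any record, let
$\Gamma$ be the conditional covariance of $x$, and reveal the spin whose row in
$\Gamma$ has the largest norm. The expected squared norm of the conditional mean
of $x$ increases by at least $\E\|\Gamma\|_F^2/N$, and it never exceeds $N$. So
after some deterministic number of at most $\sqrt N$ such steps, we have
$\E\|\Gamma\|_F^2\le N^{3/2}$. Pinning reveals $o(N)$ nats. It changes no deficit,
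and hence increases no excess and no slack.

Start with the trivial record and the models $\gamma_c$, and pin. All deficits are
zero, so by Proposition~\ref{positive} the excess and the slacks are zero. This
defines $\cF_0$. Fix $\eta'>0$. To pass from $\cF_{k-1}$ to $\cF_k$, we do the
following.
\begin{enumerate}
\item[(a)] Append $M_k$, and then an extension from $B_k$ which gives
$\ex_{B_k}\le\eta'$. Together they form one extension from $B_k$.
\item[(b)] For each $c\in B_k$ in turn, make an extension from $c$ and choose a
new model for $c$ with slack at most $\eta'$.
\item[(c)] Pin.
\end{enumerate}
By Lemma~\ref{repair}(ii) with $A=\cC$, the excess $\ex_\cC$ grows by at most
$\eta'$ in (a) and does not grow in (b). So it never exceeds $r\eta'$. By the same
lemma, each of these extensions increases $D_c$ by at most $r\eta'$ for every cell
$c$ outside the set from which it is made. Consequently the hypothesis of
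Lemma~\ref{gauss} holds at every time $k$, with a bound $\eta''=C_r\eta'$.

Let $\cN(\bar g_k,\Sigma_k)$ be the product of the models at time $k$. The models
of the cells outside $B_k$ do not change in step $k$. Lemma~\ref{gauss}, with $U$
trivial and $V$ spanned by $g_k-\bar g_k$, gives
$\E|g_k-\bar g_k|^2\le2\eta''N$. Then (R2) and (R3) hold as soon as
$8\eta''\le\eta$. Finally, (R1) follows from pinning and from the inequality
$|g_k|^2\le2\KL(\law(G|\cF_k)\|\gamma)$.
\end{proof}

\section{Proof of the hardness result}\label{s:proof}

Fix a step function $\zeta\ge0$ and $\beta>0$. Let $\Phi$ solve \eqref{pde} with
terminal value $\beta^{-1}\log(2\cosh\beta y)$. Then $\Phi(T,y)\ge|y|$ and
$\Phi(0,h)\le\Phi_\zeta(0,h)+\beta^{-1}$. By the Cole--Hopf formula, the first
three derivatives of $\Phi$ in $y$ are bounded. Hence so are $\partial_\tau\Phi$
and $\partial_\tau\partial_y\Phi$.

We write $\delta=\theta^6$, with $\theta$ small and $r\le L/\delta$, and use the
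filtration of Proposition~\ref{filtration} with $\eta\le\theta^5$. In this section
$C$ depends only on $\xi,h,L$ and $\Phi$. The symbol $\err$ denotes any term
bounded by $C_r\sqrt\eta\,N+o(N)$, where $C_r$ may also depend on $r$ and
$\theta$, but not on $\eta$.

\subsection{The martingale of the output and some estimates}

Let $m_k=\E[x|\cF_k]$ and $\Delta_k=m_k-m_{k-1}$. Then $m_r=x$ and
$\sum_k\E|\Delta_k|^2\le N$. Let $J(m)=D\varphi(m)$, a matrix with $N$ columns
$J_i(m)$. With $R=\la m,m'\ra/N$, we have
\begin{equation}\label{gram}
\la\varphi(m),\varphi(m')\ra=N\xi(R),\qquad
J(m)^\top J(m')=\xi'(R)\,\Id+\xi''(R)\,m'm^\top/N .
\end{equation}

Fix a step $k$ and write $P=P_k$, $Q=Q_k$. The \emph{load} of the spin $i$ is
\[
\ell_i:=\sum_{p}N^{1-p}\,\#\{e\in B_k\cap[N]^p:\ i\text{ occurs in }e\},
\qquad\text{so that}\quad\sum_i\ell_i\le C\delta N.
\]
For $m,m'\in[-1,1]^N$, estimating the coordinates $e$ one at a time gives
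\begin{gather}
|PJ(m)v|^2\le C\sum_i\ell_iv_i^2,\qquad
\|P(J(m)-J(m'))\|_F^2\le C\sum_i\ell_i(m_i-m_i')^2,\label{load}\\
|PD^2\varphi(m)[z,z']|^2\le
C\min\Big\{\frac{|z|^2|z'|^2}N,\ \|z'\|_\infty^2\sum_i\ell_iz_i^2\Big\},\label{hess}\\
\|J(m)\|_{op}\le C,\qquad\|J(m)-J(m')\|_{op}\le C|m-m'|/\sqrt N.\label{op}
\end{gather}

A speaker may see all the couplings of a few spins, and we move these spins first.
Let $\cH=\{i:\ell_i>\theta\}$, so that $|\cH|\le C\theta^5N$. Let $U_k$ be the
rounding of $(m_{k,i})_{i\in\cH}$ to a grid of mesh $\theta$. Then $U_k$ is
$\cF_k$-measurable and $\Ent(U_k)\le C\theta^{9/2}N$. Define the intermediate point
\[
\widetilde m_k:=m_{k-1}+u_k,\qquad
u_{k,i}:=\mathbf 1_{i\in\cH}\,\E[\Delta_{k,i}|\cF_{k-1},U_k].
\]
We have $|u_k|^2\le C\theta^5N$, $\E|u_k|^2\le\E|\Delta_k|^2$, and
$|m_{k,i}-\widetilde m_{k,i}|\le\theta$ on $\cH$. By \eqref{load},
\begin{equation}\label{bad}
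\sum_k\E\|P_k(J(m_k)-J(\widetilde m_k))\|_F^2
\le C\sum_k\big(\theta\,\E|\Delta_k|^2+\theta^2\delta N\big)\le C\theta N.
\end{equation}

\begin{lemma}\label{pin}
$\mathrm{(i)}$ We have $\E|\E[\varphi(x)|\cF_k]-\varphi(m_k)|^2=o(N)$ and
$\E|\la m_{k-1},\Delta_k\ra|=o(N)$.

$\mathrm{(ii)}$ If $V$ is an $\cF_{k-1}$-measurable subspace of dimension $O(N)$
and $y\in\{m_k,\widetilde m_k\}$, then
$\E\|\Pi_V(J(y)-J(m_{k-1}))\|_F^2=o(N)$.
\end{lemma}

\begin{proof}
Let $y$ be one of $x,m_k,\widetilde m_k$, and let $y'$ be a conditionally
independent copy given $\cF_{k-1}$. The conditional mean of $y$ is $m_{k-1}$, and
its conditional covariance has Frobenius norm at most that of $x$. By (R1), both
$\la y,y'\ra$ and $\la y,m_{k-1}\ra$ equal $|m_{k-1}|^2+o(N)$ in $L^2$. For $y=x$
the same holds at every time. Together with \eqref{gram}, this gives (i).

For (ii), let $\Lambda=J(y)-J(m_{k-1})$ and $\Lambda'=J(y')-J(m_{k-1})$. By
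\eqref{gram}, $\Lambda^\top\Lambda'$ is the sum of a matrix with bounded Frobenius
norm and of a multiple of $\Id$ whose coefficient tends to $0$ in $L^2$. Hence
\[
\E\|\Pi_V\Lambda\|_F^2\le O(\sqrt N)\,\E\big\|\E[\Lambda\Lambda^\top|\cF_{k-1}]\big\|_F
\le O(\sqrt N)\big(\E\|\Lambda^\top\Lambda'\|_F^2\big)^{1/2}=o(N).\qedhere
\]
\end{proof}

\subsection{The energy as a correlation of two martingales}

Define the martingale increments in $\R^N$
\[
Y_k:=J(\widetilde m_k)^\top P_k(g_k-g_{k-1})-b_k,\qquad
b_k:=\E\big[J(\widetilde m_k)^\top P_k(g_k-g_{k-1})\,\big|\,\cF_{k-1}\big].
\]

\begin{lemma}\label{energylemma}
We have $\E\la G,\varphi(x)\ra\le\sum_{k=1}^r\E\la x,Y_k\ra+C\theta^{1/5}N+\err$.
\end{lemma}

\begin{proof}
Let $\Gamma_k(m)=\la P_k(g_k-g_{k-1}),\varphi(m)\ra$. Since $x$ is
$\cF_r$-measurable, $\E\la G,\varphi(x)\ra=\E\la g_r,\varphi(x)\ra$. We expand
$g_r$ into increments and use (R1), Lemma~\ref{pin}(i) and (R2). This gives
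\[
\E\la G,\varphi(x)\ra=\sum_k\E\big[\Gamma_k(m_k)-\Gamma_k(m_{k-1})\big]+\err .
\]
On the other hand, $\E\la x,Y_k\ra=\E\la\nabla\Gamma_k(\widetilde m_k),\Delta_k\ra$.

\emph{Step 1: Taylor expansion.} Consider the degree $p$ part of $P_kG$ as a
$p$-linear form. Under $\gamma$, a union bound shows that its expected supremum is
at most $C\sqrt N$ over unit vectors, and at most $C\sqrt\delta\,N^{(p+1)/2}$ over
vectors of the cube. By Gaussian concentration, the expected excesses over these
bounds are $o(\sqrt N)$ and $o(N^{(p+1)/2})$, also after conditioning on an event
of probability $e^{-o(N)}$. By Jensen's inequality, the same is true for
$P_k(g_k-g_{k-1})$. At the cost of $o(N)$ terms, we may therefore use the following
bounds on the cube, for $z,z',z''\in[-2,2]^N$:
\[
|D^2\Gamma_k[z,z']|\le C|z||z'|,\qquad
|D^3\Gamma_k[z,z',z'']|\le C\min\big\{|z||z'||z''|/\sqrt N,\ \sqrt\delta\,N\big\}.
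\]
In particular $|D^3\Gamma_k[z,z,z]|\le C\delta^{1/6}|z|^2=C\theta|z|^2$. Write
$\mathsf A=D^2\Gamma_k(m_{k-1})$ and $y=\Delta_k-u_k$. Then
\[
\Gamma_k(m_k)-\Gamma_k(m_{k-1})-\la\nabla\Gamma_k(\widetilde m_k),\Delta_k\ra
=\tfrac12\mathsf A[y,y]-\tfrac12\mathsf A[u_k,u_k]
+O\big(\theta(|\Delta_k|^2+|u_k|^2)\big).
\]
The remainders have total expectation at most $C\theta N$. The restriction of $y$
to $\cH$ has squared norm at most $C\theta\delta N$. So replacing $y$ by
$y^\circ:=\Delta_k\mathbf 1_{\cH^c}$ costs at most $C\sqrt\theta N$ in total.

\emph{Step 2: the quadratic terms.} Consider two classes of pairs $(z,z')$ in the
unit ball. In $\mathcal S_1$, both vectors have at most $\sqrt\theta N$ nonzero
coordinates. In $\mathcal S_2$, the vector $z$ vanishes on $\cH$ and
$\|z'\|_\infty^2\le1/(\sqrt\theta N)$. We claim that if $\omega\in[0,1]$ and
$(z,z')\in\mathcal S_j$ are $\cF_k$-measurable, then
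\begin{equation}\label{quad}
\big|\E\,\omega\mathsf A[z,z']\big|\le C\theta^{1/5}\E\omega+\err/N .
\end{equation}
The class $\mathcal S_j$ contains a $\theta$-net of cardinality at most
$e^{\kappa_jN}$, where $\kappa_1=C\sqrt\theta\log(1/\theta)$ and
$\kappa_2=C\log(1/\theta)$. By \eqref{hess}, on $\mathcal S_j$ we have
$|PD^2\varphi(m_{k-1})[z,z']|^2\le\sigma_j^2/N$, where $\sigma_1^2=C$ and
$\sigma_2^2=C\sqrt\theta$. In both cases $\sigma_j\sqrt{\kappa_j}\le C\theta^{1/5}$.

Moving $(z,z')$ to the nearest point of the net costs $C\theta\,\E\omega+o(1)$.
Using independent randomness, let $U$ be this point with probability $\omega$, and
$(0,0)$ otherwise. Then $\Ent(U)\le\log2+\kappa_jN\,\E\omega$. The vector
$v=PD^2\varphi(m_{k-1})[U]$ is $(\cF_{k-1},U)$-measurable, and
$\E|v|^2\le\sigma_j^2\E\omega/N$. The quantity to be estimated is now
$\E\la G-g_{k-1},v\ra$. Apply (R3) at time $k-1$, with $V$ spanned by $v$. Since
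$\E\la\widetilde G,v\ra=0$, the Cauchy--Schwarz inequality gives \eqref{quad}.

Apply \eqref{quad} to $u_k/|u_k|$, with $\omega=|u_k|^2/(4N)$ and the class
$\mathcal S_1$. Next write $y^\circ=y^s+y^f$, where $y^s$ keeps the coordinates
with $(y^\circ_i)^2>|y^\circ|^2/(\sqrt\theta N)$. Then
\[
\mathsf A[y^\circ,y^\circ]=\mathsf A[y^s,y^s]+\mathsf A[y^s,y^f]+\mathsf A[y^\circ,y^f].
\]
After division by $|y^\circ|$, the first pair lies in $\mathcal S_1$ and the other
two lie in $\mathcal S_2$. We apply \eqref{quad} with $\omega=|y^\circ|^2/(4N)$.
Summing over $k$ bounds all the quadratic terms by $C\theta^{1/5}N+\err$.
\end{proof}

\subsection{Approximate supermartingale property}

Write $\zeta[t,t']=\int_t^{t'}\zeta$, and let $\mathsf G_v$ denote convolution in
$y$ with the Gaussian law of variance $v$. For $t\le t'$ and a constant
$\mu\in[-1,1]$, It\^o's formula and \eqref{pde} give
\[
\mathsf G_{t'-t}\Phi(t',y+\zeta[t,t']\mu)-\tfrac12\zeta[t,t']\mu^2\le\Phi(t,y).
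\]
Since $\mathsf G_v\Phi(t,y)$ is Lipschitz in $(v,t,y)$, it follows that for all
$t,t'\in[0,T]$ and $v,v'\ge0$,
\begin{equation}\label{verif}
\mathsf G_{v'}\Phi(t',y+\zeta[t,t']\mu)-\tfrac12\zeta[t,t']\mu^2
\le\mathsf G_v\Phi(t,y)+C|v'-v-(t'-t)|+C(t-t')_+ .
\end{equation}

Let $q_k=\max_{l\le k}|m_l|^2/N$ and $\tau_k=\xi'(q_k)$, with $\tau_{-1}=0$. Then
$\tau_r=T$, and $\E|q_k-|m_k|^2/N|=o(1)$ by Lemma~\ref{pin}(i). Define
\begin{gather*}
X_k:=h\mathbf 1+\sum_{l=1}^kY_l+\sum_{l=0}^k\zeta[\tau_{l-1},\tau_l]\,m_l,\qquad
v_{k,i}:=\la J_i(m_k),\Sigma_kJ_i(m_k)\ra,\\
\Psi_k:=\sum_{i=1}^N\E\,\mathsf G_{v_{k,i}}\Phi(\tau_k,X_{k,i}).
\end{gather*}
The variance $v_{k,i}$ accounts for the part of the local field at $m_k$ that has
not yet been revealed.

\begin{lemma}\label{super}
We have
$\Psi_r-\frac12\sum_{k=1}^r\E\,\zeta[\tau_{k-1},\tau_k]|m_k|^2\le\Psi_0+C\sqrt\theta N+\err$.
\end{lemma}

\begin{proof}
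Fix $k$. We write $m,\tau,\Sigma,X$ for the values at time $k-1$, and
$m',\tau',\Sigma'$ for those at time $k$. For a spin $i$, let $j,\tilde j,j'$ be
the $i$-th columns of $J(m)$, $J(\widetilde m_k)$ and $J(m')$. Put
\[
s_i=|P(\tilde j-j)|^2,\qquad t_i=\min(\tau+s_i,T),\qquad a_i=\zeta[\tau,t_i].
\]
These are $(\cF_{k-1},U_k)$-measurable, and $s_i+a_i\le C\theta^5$ by \eqref{op}.

\emph{Step 1: the variances.} Let $d_i$ denote any quantity bounded by
$C\sqrt{\ell_i}\,|P(j'-\tilde j)|+d_i^\circ$, where $d_i^\circ\ge0$ and
$\sum_i\E d_i^\circ=o(N)$. By the Cauchy--Schwarz inequality and \eqref{bad},
\begin{equation}\label{sumd}
\sum_k\sum_i\E|d_i|\le C\sqrt{r\delta N}\sqrt{\theta N}\le C\sqrt\theta N .
\end{equation}
By \eqref{gram} and Lemma~\ref{pin}(i), $|j'-j|^2=\tau'-\tau+d_i$. By \eqref{load},
the vectors $Pj,P\tilde j,Pj'$ have norm at most $C\sqrt{\ell_i}$, so that
$|P(j'-j)|^2=s_i+d_i$. Hence $|Q(j'-j)|^2=\tau'-\tau-s_i+d_i$. As the left side is
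nonnegative, $|t_i-\tau-s_i|$ and $(t_i-\tau')_+$ are also of the form $d_i$.

Now apply Lemma~\ref{pin}(ii) to the span of the range of $\Id-\Sigma$ and of the
columns of $\Sigma PJ(m)$ and $\Sigma QJ(m)$. With $w_i^\circ:=\la Qj,\Sigma Qj\ra$,
it gives
\begin{align}
\la Qj',\Sigma Qj'\ra&=w_i^\circ+|Q(j'-j)|^2+d_i,\nonumber\\
\la P\tilde j,\Sigma P\tilde j\ra&=\la Pj,\Sigma Pj\ra+(t_i-\tau)+d_i.\label{var1}
\end{align}
Let $\tilde v_i=\la P\tilde j,\Sigma'P\tilde j\ra$, so that
$\la Pj',\Sigma'Pj'\ra=\tilde v_i+d_i$. Since $Q\Sigma'=Q\Sigma$ by (R2), we obtain
\begin{equation}\label{var2}
v_{k,i}=w_i^\circ+\tilde v_i+(\tau'-t_i)+d_i,\qquad
v_{k-1,i}=w_i^\circ+\la Pj,\Sigma Pj\ra .
\end{equation}

\emph{Step 2: from $\tau'$ back to $t_i$.} The function
$\bar\Phi_i:=\mathsf G_{w_i^\circ}\Phi$ is $\cF_{k-1}$-measurable. We use
\eqref{var2}, and \eqref{verif} between $t_i$ and $\tau'$ with $\mu=m_i'$. Then we
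replace $m_i'$ by $m_i$ in the terms containing $a_i$. This gives
\begin{multline*}
\mathsf G_{v_{k,i}}\Phi(\tau',X_{k,i})-\tfrac12\zeta[\tau,\tau']m_i'^2\\
\le\mathsf G_{\tilde v_i}\bar\Phi_i(t_i,X_i+a_im_i+Y_{k,i})-\tfrac12a_im_i^2
+|d_i|+C\theta^5|\Delta_{k,i}|.
\end{multline*}
The last terms have total expectation at most $C\theta^5\sqrt r\,N\le C\theta^2N$.

Put $\Lambda=P(J(\widetilde m_k)-J(m))$ and
\[
z=J(m)^\top P(G-g_{k-1}),\qquad w=\Lambda^\top(G-g_{k-1})-b_k .
\]
Note that $b_k=\E[\Lambda^\top(G-g_{k-1})|\cF_{k-1}]$ and
$Y_k+J(\widetilde m_k)^\top P(G-g_k)=z+w$. Apply (R3) at time $k$, with $U$ trivial
and $V$ the range of $PJ(\widetilde m_k)$. After summing over $i$ and taking
expectations, it allows us to replace the convolution $\mathsf G_{\tilde v_i}$ by
the addition of $\la P\tilde j,G-g_k\ra$, at the cost $\err$. In the same way, (R3)
at time $k-1$ and \eqref{var2} give
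$\Psi_{k-1}=\sum_i\E\bar\Phi_i(\tau,X_i+z_i)+\err$. So it remains to bound
$\sum_i\E F_i(z_i,w_i)$, where, for real arguments,
\[
F_i(z,w):=\bar\Phi_i(t_i,X_i+a_im_i+z+w)-\tfrac12a_im_i^2-\bar\Phi_i(\tau,X_i+z).
\]

\emph{Step 3: from $t_i$ back to $\tau$.} Apply (R3) at time $k-1$ with $U=U_k$,
and with $V$ spanned by the columns of $PJ(m)$ and $PJ(\widetilde m_k)$. Let
\[
\rho=\Pi_V(G-g_{k-1}-\widetilde G),\qquad
\tilde z=J(m)^\top P\widetilde G,\qquad\tilde w=\Lambda^\top\widetilde G .
\]
Then $\E|\rho|^2\le C\theta^{9/2}N$. Given $(\cF_{k-1},U_k)$, the variables
$\tilde z_i$ and $\tilde z_i+\tilde w_i$ are centered Gaussian, with variances
$\la Pj,\Sigma Pj\ra$ and $\la P\tilde j,\Sigma P\tilde j\ra$. By \eqref{var1} and
\eqref{verif},
\[
\E F_i(\tilde z_i,\tilde w_i)\le\E|d_i| .
\]

We compare this with $\E F_i(z_i,w_i)$. We have $z-\tilde z=J(m)^\top P\rho$ and
$w-\tilde w=\Lambda^\top\rho-\E[\Lambda^\top\rho|\cF_{k-1}]$. Since
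$\|\Lambda\|_{op}^2\le C\theta^5$ by \eqref{op},
\[
\E|w-\tilde w|^2\le C\theta^{19/2}N,\qquad\E\tilde w_i^2\le C\theta^5,\qquad
\E|z|^2\le C\sum_i\ell_i+C\E|\rho|^2\le C\theta^{9/2}N .
\]
The derivatives of $F_i$ satisfy
\[
\partial_wF_i(z,w)=\partial_y\bar\Phi_i(\tau,X_i)+O(\theta^5+|z|+|w|),\qquad
\partial_zF_i(z,w)=O(\theta^5+|w|).
\]
The leading term of $\partial_wF_i$ is $\cF_{k-1}$-measurable, and
$\E[w-\tilde w|\cF_{k-1}]=0$. Therefore
\[
\sum_i\E\big[F_i(z_i,w_i)-F_i(z_i,\tilde w_i)\big]
\le C\theta^{9/4}\theta^{19/4}N=C\theta^7N .
\]
Finally, let $\chi_i=\pm(\theta^5+|\tilde w_i|)$, with the sign of
$z_i-\tilde z_i$. By \eqref{load},
\[
\sum_i\E|F_i(z_i,\tilde w_i)-F_i(\tilde z_i,\tilde w_i)|
\le C\,\E\la\rho,PJ(m)\chi\ra
\le C\big(\E|\rho|^2\big)^{1/2}\Big(\sum_i\ell_i\E\chi_i^2\Big)^{1/2}\le C\theta^7N .
\]
We sum over $k$, and use $r\theta^7\le L\theta$ together with \eqref{sumd}.
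\end{proof}

\subsection{Proof of Theorems \ref{protocol} and \ref{main}}

\begin{proof}[Proof of Theorem~\ref{protocol}]
Choose $\zeta$ and $\beta$ with $\mathsf P(\zeta)+\beta^{-1}\le\ALG+\varepsilon/3$.
This fixes the constants $C$ of the present section. Suppose that the conclusion
fails for some small $\delta$ and some $r\le L/\delta$ and $K$. Then, along an
infinite set of $N$, there are protocols for which the event
$\{H_N(x)\ge(\ALG+\varepsilon)N\}$ has probability $e^{-o(N)}$. Take an ultrafilter
containing this set, and condition $G$ on this event.

Since $\Sigma_0=\Id$, we have $v_{0,i}=\tau_0+O(1/N)$ by \eqref{gram}. Then
\eqref{verif} gives
\[
\Psi_0-\tfrac12\E\,\zeta[0,\tau_0]|m_0|^2\le N\Phi(0,h)+o(N).
\]
At the final time, $\mathsf G_v\Phi(T,y)\ge|y|$. Hence
\[
\Psi_r\ge\E\la x,X_r\ra
=\E\Big\la x,h\mathbf 1+\sum_{k=1}^rY_k\Big\ra
+\sum_{k=0}^r\E\,\zeta[\tau_{k-1},\tau_k]|m_k|^2 .
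\]
Moreover $q\le q_k$ on $[\tau_{k-1},\tau_k]$, so the last sum is at least
$N\int_0^T\zeta q\,d\tau-o(N)$. Combining these bounds with
Lemmas~\ref{energylemma} and \ref{super}, we get
\[
\ALG+\varepsilon\le\lim N^{-1}\E H_N(x)
\le\Phi(0,h)-\frac12\int_0^T\zeta q\,d\tau+C\theta^{1/5}+C_r\sqrt\eta
\le\ALG+\frac\varepsilon3+C\delta^{1/30}+C_r\sqrt\eta .
\]
Letting $\eta\to0$ gives a contradiction when $\delta\le\delta_0$, where
$\delta_0$ depends only on $\xi,h,L$ and $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (ii) was proved in Section~\ref{s:scheme}. For part (i), we may condition on
the seed and assume that the program is deterministic. Let $L'=2|\mathcal P|L+1$,
and let $\delta=\min(\delta_0,1)$, with $\delta_0$ given by Theorem~\ref{protocol}
for $(\varepsilon,L')$. Cut the address sequence into segments, ending a segment as
soon as it contains $\lfloor\delta N^p\rfloor$ terms from $[N]^p$ for some $p$. For
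large $N$ there are at most $r=\lfloor L'/\delta\rfloor$ segments, and we add empty
ones to have exactly $r$. Let $B_k$ be the set of addresses in the $k$-th segment,
and let $M_k$ be the state at its end. This is an $(r,\delta,K)$-protocol with the
same output as the program, and Theorem~\ref{protocol} applies.
\end{proof}

\end{document}
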